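# Sigma Delta quantization for arbitrary filters: an ℓ² stability criterion and the optimal distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** A coarsely quantized image is judged after it passes through a linear filter, such as the eye or a reconstruction kernel. We determine, for every summable filter and in every dimension, how small the worst-case filtered error can be, up to constants in the error and the bit rate. No quantizer with $B$ bits per pixel beats the Gaussian distortion–rate function of the filter at rate $B$ by more than a constant factor. A deterministic Sigma Delta scheme that reads the pixels in raster order attains this function, in the maximum norm, at rate $\max\{c,B-C\}$. The constants depend only on the input amplitude. The main step is a stability criterion that limits the $\ell^2$ norm of the feedback filter, where the classical criterion limits its $\ell^1$ norm. Its proof builds on the recent solution of the Komlós problem.

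We also answer a question of Lyu and Wang by constructing stable one-bit versions of their two-dimensional scheme, of every order $r$. In dimension $d$ the best possible stability constant is $(\Theta(r\log^{d-1}r))^r$. It is attained in raster order, but for $d\ge2$ it cannot be attained under their stricter causality condition.

## 1 Introduction

### 1.1 Quantization

Fix a bit depth $B\ge1$ and an amplitude $0<\mu<1$. The alphabet is
$$\mathcal A=\{-1,-1+\delta,\dots,1\},\qquad \delta=\frac{2}{2^B-1}.$$
An *image* is an array $y\in[-\mu,\mu]^{\mathbb Z^d}$, and a *quantizer* is any map $Q$ that sends images to arrays $q\in\mathcal A^{\mathbb Z^d}$. Given a nonzero real filter $\varphi\in\ell^1(\mathbb Z^d)$, the *distortion* of $Q$ is
$$\mathcal E_\varphi(Q)=\sup_y\|\varphi*(y-Q(y))\|_\infty .$$
We ask how small this can be, and how much is lost if $Q$ must work online.

There are two natural meanings of "online". Let $\preceq$ be the lexicographic order on $\mathbb Z^d$ and $\le$ the coordinatewise order. We call $Q$ *raster causal* if $q_n$ depends only on $\{y_m:m\preceq n\}$. We call it *quadrant causal* if $q_n$ depends only on $\{y_m:m\le n\}$.

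### 1.2 Sigma Delta quantization and stability

A $\Sigma\Delta$ scheme consists of a feedback filter $g$ supported in $\{n\succ0\}$ and a rule for choosing $q_n\in\mathcal A$ in the recursion
$$w_n=y_n-(g*w)_n-q_n. \tag{1.1}$$
Then $y-q=H*w$, where $H_0=1$ and $H_n=g_n$ for $n\ne0$. The scheme is useful only if $w$ stays bounded.

The standard guarantee is the $\ell^1$ criterion. For one bit, it says that the greedy rule is stable if $\|g\|_1+\mu\le2$ [An89, Gü03]. It underlies the exponentially accurate low-pass schemes of Güntürk [Gü03] and of Deift, Güntürk and Krahmer [DGK11]. Results that go beyond it treat particular filters. Examples are the nonlinear rules of Daubechies and DeVore for finite differences [DD03], and a recent analysis of second-order filters with smooth inputs [JKL26].

Engineers have long used the noise power gain $1+\|g\|_2^2$ as a design guide [AS83], although for the greedy rule it does not guarantee stability [Sc93].

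### 1.3 Noise shaping and the distortion–rate function

Write $\hat\varphi(\theta)=\sum_n\varphi_ne^{-2\pi i n\cdot\theta}$ for $\theta\in\mathbb T^d=\mathbb R^d/\mathbb Z^d$. For $b>0$ define $\sigma_b>0$ and $\Delta_\varphi(b)$ by
$$\int_{\mathbb T^d}\log_2^+\frac{|\hat\varphi|}{\sigma_b}=b,\qquad
\Delta_\varphi(b)=\Big(\int_{\mathbb T^d}\min\{|\hat\varphi|,\sigma_b\}^2\Big)^{1/2}. \tag{1.2}$$
Then $\Delta_\varphi^2$ is the distortion–rate function of Gaussian white noise under squared error weighted by $\varphi$ [Ko56].

Logarithmic integrals of this kind are known to govern noise shaping when the rounding error is modeled as white noise [GC89, DSQG08]. They also govern dithered quantization with an unbounded alphabet and entropy coding [ZKE08]. Those results concern mean-square error, and they do not show that a fixed finite alphabet is never overloaded.

### 1.4 A short review of image quantization

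Lyu and Wang [LW20] studied the two-dimensional relation $y-q=D_1D_2u$, where $D_i$ is the backward difference in the $i$th coordinate. For bit depth at least two they gave a quadrant causal scheme with bounded $u$. They deduced that a total variation decoder recovers an image with $s$ jumps with error $O(\sqrt s)$. They left open whether such a scheme exists with one bit.

Krahmer and Veselovska [KV22] observed that the $\ell^1$ criterion cannot provide one. They instead averaged one-dimensional schemes and obtained polynomial error decay for bandlimited images. Applying [Gü03] row by row gives error $2^{-c\lambda}$ when each coordinate is oversampled by a factor $\lambda$.

### 1.5 Contribution

Our main result is Theorem 3.3. For every $d$ and every $\varphi$,
$$\frac{\mu}{6}\,\Delta_\varphi(B)\ \le\ \inf_{Q}\mathcal E_\varphi(Q)\ \le\ \inf_{Q\text{ raster causal}}\mathcal E_\varphi(Q)\ \le\ \frac{66}{1-\mu}\,\Delta_\varphi(\beta),$$
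where $\beta$ depends only on $B$ and $\mu$ and satisfies
$$\beta\ \ge\ \max\Big\{10^{-4}(1-\mu)^4,\ \ B-5-\log_2\frac1{1-\mu}\Big\}. \tag{1.3}$$
So the prediction of the white noise model holds for every input and at every pixel, after a constant loss in the bit rate.

The upper bound comes from Theorem 3.1: every feedback filter with sufficiently small $\ell^2$ norm has a stable quantization rule. The $\ell^1$ criterion cannot replace this. There are frequency sets of arbitrarily small measure that no filter satisfying it suppresses uniformly by more than a factor of two (Section 4.2).

We also settle the question of Lyu and Wang (Proposition 2.1), find the optimal growth of the stability constant (Corollary 3.4), and show that quadrant causality is much weaker than raster causality (Theorem 3.5).

The results have two limitations. First, the rule in Theorem 3.1 is not known to be computable in polynomial time, although the scheme in Proposition 2.1 runs in linear time. Second, $\beta$ is not sharp. For one-dimensional low-pass filters, one bit and small amplitude, the exponent $0.102$ of [DGK11] is better than ours. We do not decide whether the entropy bound of Krahmer and Ward [KW12] is attained.

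## 2 Proposed Method

### 2.1 The encoders

We use two encoders.

- **Encoder 1** is quadrant causal. It balances the errors along every axis-parallel line of a small block and passes the remainder to later blocks.
- **Encoder 2** is raster causal. It runs (1.1) with a filter fitted to $\varphi$. It chooses each $q_n$ so that the accumulated effect of the rounding errors stays in a convex set fixed in advance.

Encoder 1 is analyzed in Section 2.2. Section 2.3 fixes notation and Section 2.4 lists error bounds for Encoder 2. The main theorems are proved in Section 3, and two auxiliary constructions are in the appendix.

### 2.2 One-bit Sigma Delta quantization in higher dimensions

**Proposition 2.1.** *Let $d,r\ge1$ and $\mu<1$. There is a constant $U=U(d,r,\mu)$ with the following property. For every $N$ there is a quadrant causal map from arrays $y\in[-\mu,\mu]^{\{1,\dots,N\}^d}$ to arrays $q$ with entries $\pm1$ such that*
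$$y-q=D_1^r\cdots D_d^r\,u,\qquad \|u\|_\infty\le U,$$
*with zero boundary values. It uses $O_{d,r,\mu}(1)$ operations per pixel.*

For $d=2$ and $r=1$ these are conditions (A1′)–(A3′) of [LW20]. By rescaling, they can be met for inputs in $[a,b]$ with any two-letter alphabet $\{a-\epsilon,b+\epsilon\}$, $\epsilon>0$.

*Proof.* Let $b\ge r$ be a large integer. By padding with zeros we may assume that $b$ divides $N$. Put $I_j=\{jb+1,\dots,jb+b\}$. The *moments* of a sequence $z$ on $I_j$ are
$$\sum_{t\in I_j}\Big(\frac{t-jb}{b}\Big)^kz_t,\qquad 0\le k<r.$$

Define a linear operator $A$ on sequences as follows. On $I_0$ let $Az=0$. On $I_{j+1}$ let $Az$ be the polynomial of degree less than $r$ such that $\sum_{I_{j+1}}p\,Az=\sum_{I_j}p\,z$ for all polynomials $p$ of degree less than $r$. The Gram matrices of this linear system, divided by $b$, converge to a positive definite matrix as $b\to\infty$. Hence $|Az|$ on $I_{j+1}$ is at most $C_r/b$ times the largest absolute moment of $z$ on $I_j$. In particular $\|Az\|_\infty\le C_r\|z\|_\infty$.

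If $z$ is supported in $I_j$, then $z-Az$ annihilates polynomials of degree less than $r$. Its $r$-fold cumulative sum is therefore supported in $I_j\cup I_{j+1}$. So $1-A=D^rS$, where $S$ is lower triangular and has $\ell^\infty$ operator norm at most $2(1+C_r)(2b)^r$.

Let $A_i$ and $S_i$ act on the $i$th coordinate. We run the recursion
$$w_n=x_n-q_n,\qquad x=y+w-\prod_{i=1}^d(1-A_i)\,w .$$
The blocks $I_{j_1}\times\dots\times I_{j_d}$ are processed in raster order, as are the pixels in each block. The value $x_n$ involves only $y_n$ and entries $w_m$ with $m\le n$ in earlier blocks. We have $y-q=D_1^r\cdots D_d^ru$ with $u=S_1\cdots S_dw$. It remains to choose $q$ so that $w$ is bounded.

We use Spencer's hyperbolic cosine potential [Sp77]. For each axis-parallel line $\ell$ of the current block, let $t_\ell$ be the number of its pixels already processed. Let $s_{\ell,k}$ be the $k$th moment of $w$ along $\ell$, summed over those pixels. Put
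$$\Theta=\sum_{\ell}\sum_{k<r}e^{-t_\ell/(2b)}\cosh\big(s_{\ell,k}/\sqrt b\big).$$
Choose $q_n=\pm1$ to minimize the updated $\Theta$, breaking ties in favor of $+1$. Only the lines through $n$ change, so this rule is quadrant causal.

Suppose that $|x_n|\le1$ throughout the block. If $q_n$ were a random sign with mean $x_n$, Hoeffding's lemma would give $\mathbb Ee^{\alpha w_n}\le e^{\alpha^2/2}$, and $\Theta$ would not increase in expectation. So it does not increase under our rule. Its initial value is $drb^{d-1}$. Hence all line moments in the completed block are at most
$$T=\sqrt b\,\ln(4drb^{d-1})$$
in absolute value.

Conversely, if this moment bound holds in all earlier blocks, then $|x_n-y_n|\le(1+C_r)^dT/b$ in the current block. For large $b$ this is at most $1-\mu$. By induction $|x|\le1$ and $|w|\le2$ everywhere. ∎

**Remark 2.2.** The total variation bound of [LW20] for two-dimensional quantization uses only the bound on $u$. With $U$ in place of their $\delta/2$, it therefore holds with one bit per pixel.

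### 2.3 Notation

Set
$$\nu=\frac{1-\mu}{\delta},\qquad \gamma=\min\{1,\nu/2\},\qquad G=\frac{\gamma(\nu-\gamma)}5,\qquad \beta=\tfrac12\log_2(1+G^2). \tag{2.1}$$
Since $\nu\ge(1-\mu)/2$, we have $G\ge(1-\mu)^2/80$, which gives the first bound in (1.3). If $\nu\ge2$, then $B\ge3$ and $G\ge\nu/10\ge(1-\mu)2^B/23$, which gives the second. If $\nu<2$, the second bound is negative and holds trivially.

Our lower bounds hold even for the mean-square distortion $\overline{\mathcal E}_\varphi(Q)\le\mathcal E_\varphi(Q)$, defined by
$$\overline{\mathcal E}_\varphi(Q)^2=\limsup_{N\to\infty}\ \sup_y\ N^{-d}\sum_{n\in\{1,\dots,N\}^d}\big|\varphi*(y-Q(y))\big|_n^2 .$$

Let $h$ be the filter with $h*u=D_1^r\cdots D_d^ru$. A quantizer on $\mathbb Z^d$ is *stable of order $r$ with constant $U$* if for every image $y$ there is a $u$ with $y-Q(y)=h*u$ and $\|u\|_\infty\le U$. In that case
$$\overline{\mathcal E}_\varphi(Q)\le U\qquad\text{whenever }\varphi\in\ell^1\text{ and }|\hat\varphi\hat h|\le1. \tag{2.2}$$
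To see this, apply Parseval's identity to the part of $u$ inside the box. The part outside contributes $o(N^{d/2})$ to the $\ell^2$ norm on the box, because $\varphi*h\in\ell^1$.

Constants denoted $c,C$, and those implicit in $\asymp$ and $\Theta(\cdot)$, may depend on $d,B,\mu$.

### 2.4 Error bounds for three classes of filters

**Class 1: arbitrary frequency bands.** Suppose that $|\hat\varphi|\le1$, that $\hat\varphi=0$ off a set $\Omega$, and that $|\hat\varphi|=1$ on a set $\Omega'$ of positive measure. By (1.2), $\sigma_\beta\le2^{-\beta/|\Omega|}$ and $\sigma_B\ge2^{-B/|\Omega'|}$. Theorem 3.3 places the optimal distortion between
$$\frac\mu6|\Omega'|^{1/2}\,2^{-B/|\Omega'|}\qquad\text{and}\qquad\frac{66}{1-\mu}|\Omega|^{1/2}\,2^{-\beta/|\Omega|}.$$
The shape of the band plays no role.

**Class 2: Gaussian blur.** Let $\varphi_n$ be proportional to $e^{-|n|^2/\lambda^2}$, with sum one. Then $\hat\varphi(\theta)\asymp e^{-\pi^2\lambda^2|\theta|^2}$ on $[-\frac12,\frac12]^d$. At the level $\sigma=e^{-t}$, with $C\le t\le\lambda^2$, the first integral in (1.2) is $\asymp t^{1+d/2}\lambda^{-d}$. So the optimal distortion is $\exp(-\Theta(\lambda^{2d/(d+2)}))$ as $\lambda\to\infty$.

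**Class 3: repeated summation in every coordinate.** Here $\hat\varphi=1/\hat h$, and the distortion becomes the stability constant. This class is treated in Corollary 3.4.

## 3 Main theorems and their proofs

### 3.1 An $\ell^2$ criterion for stability

The criterion does not need translation invariance, so we state it for matrices.

**Theorem 3.1.** *Let $\Lambda\subset\mathbb Z^d$ be finite. Let $\Gamma=(\Gamma_{m,n})_{m\in\mathbb Z^d,\,n\in\Lambda}$ be a real matrix with $\Gamma_{m,n}=0$ unless $m\succ n$, whose columns have $\ell^2$ norm at most $G$. Let $\Psi$ be a real matrix with countably many rows and columns indexed by $\Lambda$, whose columns have $\ell^2$ norm at most $V$, where $V>0$.*

*Then there is a deterministic raster causal rule for choosing $q_n\in\mathcal A$ such that, for every $y\in[-\mu,\mu]^\Lambda$, the recursion $w_n=y_n-(\Gamma w)_n-q_n$ satisfies*
$$\|w\|_\infty\le2\delta,\qquad\|\Gamma w\|_\infty\le1-\mu,\qquad\|\Psi w\|_\infty\le\frac{8\delta V}{\gamma}.$$

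None of these bounds depends on $\Lambda$. By comparison, unbiased random rounding with a union bound requires the column norms of $\Gamma$ to be $O(1/\sqrt{\log|\Lambda|})$. That argument gives nothing on an infinite lattice.

#### 3.1.1 Proof of Theorem 3.1

The proof rests on a rounding game. The vectors in the game are known in advance, but the permitted coefficients are revealed one at a time.

The method comes from the solution of the Komlós problem. The lifting and rearrangement are due to Guo, Fang and Lu [GFL26], who build on Banaszczyk [Ba98]. The induction on barycenters is due to Karingula and Lovett [KL26]. A related induction for lattice coverings appears in [BS97].

Quantization needs two further features. The offsets must be arbitrary and adaptive, because of the feedback. The bound $L$ on the coefficients must be allowed to approach $1$, because of the one-bit alphabet.

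For a probability density $\rho$ on $\mathbb R^M$, write $\tau_\rho(v)=\frac12\|\rho(\cdot+v)-\rho\|_1$.

**Lemma 3.2.** *Let $L>1$. Let $\rho$ be a probability density with barycenter $\bar x$ that vanishes outside a bounded convex set $K\subset\mathbb R^M$. Let $v_1,\dots,v_n\in\mathbb R^M$ satisfy*
$$\tau_\rho(sv_i)\le\kappa|s|\quad\text{for all }s\in\mathbb R\text{ and all }i,\qquad\text{where }\kappa=\frac{3(L-1)}{2L^2}.$$
*Then there are functions $z_i=z_i(p_1,\dots,p_i)\in(p_i+\mathbb Z)\cap(-L,L)$ such that*
$$\bar x+\sum_{i=1}^nz_iv_i\in K\qquad\text{for all }p\in\mathbb R^n .$$

*Proof.* We use induction on $n$, for all $M$ simultaneously. For $n=0$, the barycenter lies in $K$ by convexity.

Let $n\ge1$ and $v=v_n$. For $x\in\mathbb R^M$, the set
$$J(x)=\{s\in(-L,L):x+sv\in K\}$$
is an interval. Denote its length by $\ell(x)$. Since $K$ is convex, $(1-\alpha)J(x)+\alpha J(x')\subset J((1-\alpha)x+\alpha x')$ for $0\le\alpha\le1$. Hence
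$$K^+=\{(x,t):0<t<\ell(x)\}\subset\mathbb R^{M+1}$$
is bounded and convex. Define
$$m_x(a)=\big|\{s\in(-L,L):\rho(x+sv)>a\}\big|,\qquad
\rho^+(x,t)=\frac1{2L}\int_0^\infty\mathbf 1_{\{0<t<m_x(a)\}}\,da .$$
Since $m_x(a)\le\ell(x)$, the function $\rho^+$ vanishes outside $K^+$. We check three properties.

*Mass and horizontal mean.* The layer cake formula gives
$$\int\rho^+(x,t)\,dt=\frac1{2L}\int_{-L}^L\rho(x+sv)\,ds .$$
So $\rho^+$ is a probability density, and its barycenter has the form $(\bar x,\bar t)$.

*Vertical mean.* We have
$$\int t\,\rho^+(x,t)\,dt=\frac1{4L}\int_0^\infty m_x(a)^2da=\frac1{4L}\iint_{(-L,L)^2}\min\{\rho(x+sv),\rho(x+s'v)\}\,ds\,ds'.$$
The integral of the minimum over $x$ equals $1-\tau_\rho((s-s')v)$. Therefore
$$\bar t\ \ge\ \frac1{4L}\Big(4L^2-\frac{8\kappa L^3}{3}\Big)=1 .$$

*Horizontal shifts.* For all $x,x'$,
$$\int|\rho^+(x,t)-\rho^+(x',t)|\,dt\le\frac1{2L}\int_0^\infty|m_x(a)-m_{x'}(a)|\,da\le\frac1{2L}\int_{-L}^L|\rho(x+sv)-\rho(x'+sv)|\,ds .$$
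Taking $x'=x+v'$ and integrating over $x$ gives $\tau_{\rho^+}((v',0))\le\tau_\rho(v')$ for every $v'\in\mathbb R^M$.

We may thus apply the induction hypothesis to $\rho^+$, $K^+$ and the vectors $(v_i,0)$, $i<n$. It provides $z_1,\dots,z_{n-1}$ such that $x=\bar x+\sum_{i<n}z_iv_i$ satisfies $(x,\bar t)\in K^+$. So $\ell(x)>\bar t\ge1$. An interval of length greater than one meets $p_n+\mathbb Z$, whatever $p_n$ is. Let $z_n$ be the least point of $J(x)\cap(p_n+\mathbb Z)$. ∎

*Proof of Theorem 3.1.* Put $L=1+\gamma\le2$. For $n\in\Lambda$, form the vector
$$v_n=\Big(\frac{\Gamma_{\cdot,n}}{\nu-\gamma},\ \frac{\gamma\,\Psi_{\cdot,n}}{8V}\Big),\qquad\|v_n\|_2\le\gamma\sqrt{\tfrac1{25}+\tfrac1{64}}\le\frac{3\gamma}{4\pi}.$$
In all but finitely many coordinates we have $\sum_n|v_n|<1/2$. In those coordinates, any combination with coefficients in $(-L,L)$ has absolute value less than one. We discard them and regard $v_n$ as an element of $\mathbb R^M$.

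Let $K=(-1,1)^M$. As in [SV26, GFL26], take $\rho=f^2$, where $f(x)=\prod_j\cos(\pi x_j/2)$ on $K$ and $f=0$ elsewhere. This density has barycenter zero. The partial derivatives of $f$ are orthogonal in $L^2$ and each has norm $\pi/2$. By the Cauchy–Schwarz inequality,
$$\tau_\rho(sv_n)\le\|f(\cdot+sv_n)-f\|_2\le\frac\pi2|s|\,\|v_n\|_2\le\frac{3\gamma}8|s|\le\frac{3(L-1)}{2L^2}|s| .$$
So Lemma 3.2 applies to the vectors $v_n$, listed in raster order.

At pixel $n$, compute $x_n=y_n-(\Gamma w)_n$, which involves only earlier values of $w$. Supply the offset $p_n=(x_n-1)/\delta$ to the lemma, and set
$$w_n=\delta z_n,\qquad q_n=x_n-w_n\in1+\delta\mathbb Z .$$
This rule is raster causal. The lemma gives $|w_n|<(1+\gamma)\delta$ and $\sum_nz_nv_n\in K$. Hence
$$\|\Gamma w\|_\infty\le(\nu-\gamma)\delta\le1-\mu,\qquad \|\Psi w\|_\infty\le8\delta V/\gamma .$$
Finally,
$$|q_n|<\mu+(\nu-\gamma)\delta+(1+\gamma)\delta=1+\delta .$$
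The points of $1+\delta\mathbb Z$ in $(-1-\delta,1+\delta)$ are exactly those of $\mathcal A$. ∎

### 3.2 The optimal distortion

**Theorem 3.3.** *Let $\varphi\in\ell^1(\mathbb Z^d)$ be real and nonzero.*

*(a) There is a raster causal quantizer $Q$ with $\mathcal E_\varphi(Q)\le\dfrac{66}{1-\mu}\,\Delta_\varphi(\beta)$.*

*(b) Every quantizer $Q$, causal or not, satisfies $\overline{\mathcal E}_\varphi(Q)\ge\dfrac\mu6\,\Delta_\varphi(B)$.*

**Corollary 3.4.** *For every $r\ge2$ there is a raster causal quantizer that is stable of order $r$ with constant $(Cr\log^{d-1}r)^r$. No quantizer is stable of order $r$ with a constant smaller than $(cr\log^{d-1}r)^r$.*

For $d=1$ this recovers the growth rate found by Güntürk [Gü03].

#### 3.2.1 Proofs of Theorem 3.3 and Corollary 3.4

*Proof of Theorem 3.3(a).* Put
$$\omega=2^\beta\min\{1,\sigma_\beta/|\hat\varphi|\}.$$
This function is even and bounded, and $\int\log\omega=0$ by (1.2). Lemma 4.1 gives a real filter $H\in\ell^2$, supported in $\{n\succeq0\}$, with $H_0=1$ and $|\hat H|\le\omega$. Let $g$ be $H$ with its coefficient at $0$ removed, and define $\psi$ by $\hat\psi=\hat\varphi\hat H$. By Parseval's identity,
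$$\|g\|_2^2\le4^\beta-1=G^2,\qquad\|\psi\|_2\le2^\beta\Delta_\varphi(\beta).$$

Apply Theorem 3.1 on $\Lambda=\{-N,\dots,N\}^d$, with $\Gamma_{m,n}=g_{m-n}$ and $\Psi_{m,n}=\psi_{m-n}$. Extend $w$ by zero and put $e^{(N)}=H*w$. Then $e^{(N)}=y-q$ on $\Lambda$, and $|e^{(N)}|\le1$ off $\Lambda$. Moreover,
$$\|\varphi*e^{(N)}\|_\infty=\|\psi*w\|_\infty\le\frac{8\delta(1+G)}\gamma\,\Delta_\varphi(\beta)\le\frac{66}{1-\mu}\,\Delta_\varphi(\beta). \tag{3.1}$$
The last step uses $\delta/\gamma\le8/(1-\mu)$ and $\delta G/\gamma\le1/5$.

Now fix a free ultrafilter on the values of $N$, and let $Q(y)_n$ be the limit of $q_n$ along it. The limit is raster causal. The arrays $e^{(N)}$ are bounded by $2$ and converge pointwise to $y-Q(y)$ along the ultrafilter. Since $\varphi\in\ell^1$, the bound (3.1) passes to the limit. ∎

*Proof of Theorem 3.3(b).* Let $\Lambda=\{1,\dots,N\}^d$, $P=N^d$ and $E=\overline{\mathcal E}_\varphi(Q)$. Let $\Phi$ be the $P\times P$ matrix of convolution with $\varphi$ on $N$-periodic arrays. Its singular values are $|\hat\varphi(k/N)|$, $k\in\Lambda$.

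Because $\varphi\in\ell^1$, periodic and ordinary convolution of a bounded array differ by $o(\sqrt P)$ in $\ell^2(\Lambda)$. So for every $y\in[-\mu,\mu]^\Lambda$ there is a $q\in\mathcal A^\Lambda$ with
$$\|\Phi(y-q)\|_2^2\le P\,(E^2+o(1)),$$
where the $o(1)$ is uniform in $y$. Taking the first such $q$ in a fixed list makes it a measurable function of $y$.

Let the entries of $y$ be independent with density $\mu^{-1}\cos^2(\pi t/2\mu)$ on $[-\mu,\mu]$. This density has Fisher information $J=\pi^2/\mu^2$. Let $\xi$ be an independent standard Gaussian vector, and put $Z_t=\sqrt t\,\Phi y+\xi$. We bound the mutual information $I(y;Z_t)$, measured in nats, from both sides.

The variable $q$ takes at most $2^{BP}$ values. Given $q$, compare the law of $Z_t$ with the standard Gaussian centered at $\sqrt t\,\Phi q$. This yields
$$I(y;Z_t)\le BP\ln2+I(y;Z_t\mid q)\le BP\ln2+\frac t2\,\mathbb E\|\Phi(y-q)\|_2^2 . \tag{3.2}$$

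For the other direction we use two standard facts. Let $\Sigma_t$ be the covariance matrix of $y-\mathbb E[y\mid Z_t]$.

- The I–MMSE identity [GSV05] states that $\frac{d}{dt}I(y;Z_t)=\frac12\operatorname{tr}(\Phi\Sigma_t\Phi^T)$.
- The van Trees inequality [VT68] states that $\Sigma_t-(J\,\mathrm{Id}+t\Phi^T\Phi)^{-1}$ is positive semidefinite.

Integrating in $t$ gives
$$I(y;Z_t)\ge\tfrac12\ln\det\big(\mathrm{Id}+tJ^{-1}\Phi^T\Phi\big). \tag{3.3}$$

Take $t=2J/\sigma_B^2$ and put $X=|\hat\varphi|^2/\sigma_B^2$. By (1.2), $2B\ln2=\int\ln^+X$. Combine (3.2) and (3.3), divide by $P/2$, and let $N\to\infty$. We obtain
$$\frac{2JE^2}{\sigma_B^2}\ \ge\ \int\big(\ln(1+2X)-\ln^+X\big)\ \ge\ \ln2\int\min\{1,X\}\ =\ \frac{\ln2}{\sigma_B^2}\,\Delta_\varphi(B)^2 .$$
The result follows because $\ln2/(2\pi^2)>1/36$. ∎

*Proof of Corollary 3.4.* Formula (1.2) makes sense with $1/\hat h$ in place of $\hat\varphi$, since $\log|\hat h|$ is integrable. Call the resulting function $\Delta(b)$.

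Write $|\hat h|=p^r$, where $p(\theta)=\prod_i|1-e^{2\pi i\theta_i}|$. For $0<x\le1/2$, the set $\{p<x\}$ has measure $m(x)\asymp x\log^{d-1}(1/x)$. At the level $\sigma=x^{-r}$, the first integral in (1.2) equals
$$\frac r{\ln2}\int_0^x\frac{m(t)}t\,dt\asymp r\,x\log^{d-1}(1/x).$$
So for fixed $b$ and large $r$ we have $\sigma_b=x^{-r}$, with $x\asymp1/(r\log^{d-1}r)$ and $m(x)\asymp1/r$. Since $\sigma_b\,m(x)^{1/2}\le\Delta(b)\le\sigma_b$, it follows that
$$\Delta(b)^{1/r}\asymp r\log^{d-1}r\qquad\text{for }b\in\{\beta,B\}.$$
After adjusting the constants, this holds for all $r\ge2$.

For the upper bound, repeat the proof of Theorem 3.3(a) with $\hat\varphi=1/\hat h$. The function $\hat\psi=\hat H/\hat h$ is still bounded. The array $u^{(N)}=\psi*w$ satisfies $h*u^{(N)}=e^{(N)}$ and the bound in (3.1). Its limit along the ultrafilter is the required $u$.

For the lower bound, suppose that $Q$ is stable with constant $U$. Put $\hat\varphi_\epsilon=\overline{\hat h}/(|\hat h|^2+\epsilon)$. This function is smooth, so $\varphi_\epsilon\in\ell^1$, and $|\hat\varphi_\epsilon\hat h|\le1$. By (2.2) and Theorem 3.3(b), $U\ge\frac\mu6\Delta_{\varphi_\epsilon}(B)$. As $\epsilon\downarrow0$ we have $|\hat\varphi_\epsilon|\uparrow1/|\hat h|$. Monotone convergence in (1.2) gives $\Delta_{\varphi_\epsilon}(B)\to\Delta(B)$. ∎

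### 3.3 The price of quadrant causality

**Theorem 3.5.** *Let $d\ge2$ and let $Q$ be quadrant causal. If $0<\eta\le1/4$ and $|\hat\varphi|\ge M>0$ on $[-2\eta,2\eta]^d$, then*
$$\overline{\mathcal E}_\varphi(Q)\ge M\exp\big(-C\eta^{-1}\log(1/\eta)\big).$$
*If $Q$ is stable of order $r$ with constant $U$, then $U\ge(cr/\log r)^{dr}$ for all large $r$.*

**Remark 3.6.** Consider a low-pass filter whose band has side $\asymp1/\lambda$. Quadrant causal quantizers have distortion at least $e^{-C\lambda\log\lambda}$, whereas raster causal quantizers reach $e^{-c\lambda^d}$. Similarly, for $d=2$ the stability constant is at least $r^{(2-o(1))r}$ under quadrant causality, against $r^{(1+o(1))r}$ in raster order.

#### 3.3.1 Proof of Theorem 3.5

We first extract a linear filter from $Q$. Let $\Lambda=\{1,\dots,N\}^d$ and $E=\overline{\mathcal E}_\varphi(Q)$. Let the $y_n$, $n\in\Lambda$, be independent and uniform on $2^B+1$ equally spaced points spanning $[-\mu,\mu]$. Let $y=0$ elsewhere. Put $e=y-Q(y)$ and
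$$\varepsilon_n=e_n-\mathbb E[e_n\mid y_m,\ m\ne n],\qquad n\in\Lambda .$$

When the other inputs are fixed, two values of $y_n$ must produce the same $q_n$. Hence $\|\varepsilon_n\|_{L^2}\ge c$. If $m\not\ge n$, then $e_m$ does not depend on $y_n$, and neither does $\varepsilon_m$. Both are therefore orthogonal to $\varepsilon_n$. In particular the $\varepsilon_n$ are pairwise orthogonal.

Define
$$H^n_k=\frac{\mathbb E[e_{n+k}\,\varepsilon_n]}{\|\varepsilon_n\|_{L^2}} .$$
This filter is supported in $\{k\ge0\}$, is bounded by $2$, and has $H^n_0\ge c$. For each $m$, Bessel's inequality gives
$$\sum_{n\in\Lambda}(H^n_{m-n})^2\le4,\qquad\sum_{n\in\Lambda}(\varphi*H^n)_{m-n}^2\le\mathbb E(\varphi*e)_m^2 .$$
Sum over $m\in\Lambda$ and apply Markov's inequality in $n$. For large $N$ we find an $n$, at distance at least $\sqrt N$ from the boundary of $\Lambda$, with
$$\sum_{m\in\Lambda}(H^n_{m-n})^2\le12,\qquad\sum_{m\in\Lambda}(\varphi*H^n)_{m-n}^2\le3E^2+o(1).$$
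Take a pointwise limit along a subsequence of $N$. This gives a filter $H$ supported in $\{k\ge0\}$ with
$$H_0\ge c,\qquad\|H\|_2^2\le12,\qquad\|\varphi*H\|_2^2\le3E^2 .$$

Next we restrict $\hat H$ to diagonal lines. For almost every $(s_2,\dots,s_d)$, the function $t\mapsto\hat H(t,t+s_2,\dots,t+s_d)$ is a square-summable power series in $e^{-2\pi it}$ with constant term $H_0$. By Jensen's inequality, the mean of $\log|\hat H|$ on this line is at least $\log H_0$.

Average over $|s_i|\le\eta$. The lines fill a set $T$ of measure $(2\eta)^{d-1}$. The part $T_0$ where $|t|\le\eta$ has relative measure $2\eta$ and lies in $[-2\eta,2\eta]^d$. So $\int_{T_0}|\hat H|^2\le3E^2/M^2$. By concavity of the logarithm on $T_0$ and on $T\setminus T_0$,
$$2\log c\ \le\ 2\eta\log\frac{3E^2}{M^2(2\eta)^d}+(1-2\eta)\log\frac{24}{(2\eta)^{d-1}} .$$
Rearranging proves the first assertion.

For the second, let $\eta=(\log r)/r$ and $M=(6\pi\eta)^{-dr}$. Choose a smooth even function $0\le\hat\varphi\le M$ that equals $M$ on $[-2\eta,2\eta]^d$ and vanishes off $[-3\eta,3\eta]^d$. Then $|\hat\varphi\hat h|\le1$. By (2.2) and the first assertion, $U\ge Me^{-Cr}$. ∎

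## 4 Appendix

### 4.1 Construction of the feedback filter

The next lemma is a weak form of the Szegő factorization for half-spaces, due to Helson and Lowdenslager [HL58]. We include a short proof.

**Lemma 4.1.** *Let $\omega\ge0$ be an even bounded function on $\mathbb T^d$ such that $\log\omega$ is integrable with mean zero. Then there is a real $H\in\ell^2(\mathbb Z^d)$, supported in $\{n\succeq0\}$, with $H_0=1$ and $|\hat H|\le\omega$ almost everywhere.*

*Proof.* Let $\ell_j(\theta)=\sum_nc_{j,n}e^{-2\pi in\cdot\theta}$ be the Fejér means of $\log\omega$. Their coefficients are real and even, and $c_{j,0}=0$. Also $\ell_j\le\log\|\omega\|_\infty$, and $\ell_j\to\log\omega$ in $L^1$. Hence $e^{\ell_j}\to\omega$ in $L^2$. Define
$$\hat H^{(j)}(\theta)=\exp\Big(2\sum_{n\succ0}c_{j,n}e^{-2\pi in\cdot\theta}\Big).$$
The set $\{n\succ0\}$ is closed under addition. So $H^{(j)}$ is real, is supported in $\{n\succeq0\}$, and has $H^{(j)}_0=1$. Moreover $|\hat H^{(j)}|=e^{\ell_j}$.

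Let $H$ be a weak limit point of $H^{(j)}$ in $\ell^2$. It inherits the first three properties. It also satisfies $\int_F|\hat H|^2\le\int_F\omega^2$ for every measurable set $F$, which gives $|\hat H|\le\omega$ almost everywhere. ∎

### 4.2 A band that the $\ell^1$ criterion cannot suppress

Let $d=1$ and fix $k\ge2$. Let $p\equiv1\pmod{2k}$ be a large prime. Let $\Omega$ be the union of the arcs of length $1/p$ centered at the points $j/p$, where $j$ runs over the nonzero $k$th powers modulo $p$. This set is symmetric and has measure less than $1/k$.

Consider the average of $e^{-2\pi in\theta}$ over $\Omega$ for $n\ne0$. It vanishes if $p$ divides $n$. Otherwise the Gauss sum bound shows that its modulus is at most $k\sqrt p/(p-1)$. So for large $p$, every filter with $H_0=1$ and $\|g\|_1\le2$ satisfies $\sup_\Omega|\hat H|\ge1/2$.

On the other hand, choose a smooth even function $0\le\hat\varphi\le1$ that equals one on $\Omega$ and has support of measure at most $2/k$. Theorem 3.3 gives a one-bit quantizer with distortion at most $C\,2^{-\beta k/2}$, uniformly in $p$.
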